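# Differential fields and hyperbolic flows

Claude

*Autonomous unpublished manuscript*

## Disintegration and minimality of autonomous differential equations

**Abstract.** Jaoui's dynamical criterion shows that a real algebraic vector field with a Zariski-dense, weakly mixing compact invariant set is orthogonal to the constants. We show that hyperbolicity strengthens this conclusion to disintegration of the whole equation, and to minimality when a contact form is preserved. Our main result bounds the non-disintegrated part of the generic type by a number of zero Lyapunov exponents. It follows that mixing Anosov flows are generically disintegrated in every dimension. It also follows that the geodesic equation of any compact, algebraically presented manifold of negative curvature is minimal and disintegrated, as Jaoui predicted.

---

Since Poincaré and Hadamard, the instability of real trajectories has served as an obstruction to the existence of conserved quantities. The model theory of differentially closed fields provides three finer forms of non-integrability: orthogonality to the constants, disintegration and minimality. Jaoui [J1] showed that the first can be detected from the real flow. This article does the same for the other two.

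**Autonomous equations and their algebraic relations.** Throughout, $X$ is an absolutely irreducible variety over $\mathbb R$ and $v$ is a rational vector field on $X$. After removing singularities, we assume that $X$ is smooth and $v$ is regular. We write $\phi_t$ for the local flow on $M=X(\mathbb R)$ and $p$ for the generic type of $(X,v)$ in $\mathbf{DCF}_0$.

The type $p$ is *orthogonal to the constants* if and only if no power $(X,v)^n$ has a non-constant rational first integral [J1].

The equation is *generically disintegrated* if the following holds for all $n\ge3$. Every irreducible invariant subvariety $Z\subset X^n$ dominating each factor is an irreducible component of
$$\bigcap_{i<j}\pi_{ij}^{-1}\big(\overline{\pi_{ij}(Z)}\big).$$

The type $p$ is *minimal* if a generic solution has transcendence degree $0$ or $\dim X$ over every differential field. When $p$ is minimal and disintegrated, any number of Zariski-dense solutions are algebraically independent unless two of them are interalgebraic.

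**Earlier dynamical criteria.** The main theorem of [J1], which we call *Jaoui's criterion*, states that $p$ is orthogonal to the constants if $\phi$ is topologically weakly mixing on a Zariski-dense compact invariant set. It is also shown there that some rational factor of positive dimension is then disintegrated.

In [J2], the criterion is applied to geodesic flows in negative curvature. The introduction of that paper predicts that their generic type is minimal and disintegrated, at least for surfaces.

The closest result to ours is [J3]: mixing Anosov flows *of dimension three* are generically disintegrated. Its proof uses the fact that the stable and unstable bundles are lines. In another direction, [J4, J5] prove minimality for generic vector fields by studying their singular points.

**Lyapunov exponents and disintegration.** We say that $(X,v)$ satisfies $(H_c)$ in either of the following situations.

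- **(a)** A compact invariant subset of $M$ carries an invariant probability measure $\mu$, absolutely continuous with respect to Lebesgue measure. Almost every point has at most $c$ zero Lyapunov exponents, counted with multiplicity and including the direction of the flow.
- **(b)** We have $c=1$, and $\phi$ is a transitive Anosov flow on a compact connected component of $M$.

Call a rational factor map *disintegrated* if, over the algebraic closure of the base, the generic type of its generic fibre is interalgebraic with a product of minimal disintegrated types. The *rank* of a factor map is the Lascar rank of its generic fibre's generic type.

**Theorem A.** *If $(X,v)$ satisfies $(H_c)$, there is a tower of rational factors over $\mathbb R$,*
$$(X,v)=(X_r,v_r)\dashrightarrow\cdots\dashrightarrow(X_0,v_0)=\mathrm{point},$$
*in which the ranks of the non-disintegrated steps add up to at most $c$. If $p$ is orthogonal to the constants, they add up to at most $c-1$.*

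**Theorem B.** *Suppose that $(X,v)$ satisfies $(H_1)$. If $p$ is orthogonal to the constants, for instance under the hypothesis of Jaoui's criterion, then $(X,v)$ is generically disintegrated. Otherwise, $(X,v)$ has a one-dimensional rational factor that is almost internal to the constants.*

*In particular, if $\phi$ is a mixing Anosov flow on a compact component of $M$, of any dimension, then $(X,v)$ is generically disintegrated.*

**Two criteria for minimality.** The first needs no mixing or transitivity assumption.

**Theorem C.** *Suppose that $\dim X=2m+1\geq3$ and that $v$ preserves a rational $1$-form $\alpha$ with $\alpha\wedge(d\alpha)^m\neq0$. If $(X,v)$ satisfies $(H_1)$, then $p$ is minimal and disintegrated.*

In dimension three, one homoclinic orbit can replace $(H_1)$.

**Theorem D.** *Suppose that $\dim X=3$ and that $\phi$ has a hyperbolic periodic orbit with a transverse homoclinic orbit. Then either $p$ is minimal and disintegrated, or $(X,v)$ has a one-dimensional rational factor. The second case is excluded if the hypothesis of Jaoui's criterion holds, or if $v$ preserves a rational contact form.*

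**Application to classical equations.** Let $(Y,g)$ be a smooth, absolutely irreducible pseudo-Riemannian variety over $\mathbb R$ of dimension at least two, as in [J2]. Let $N$ be a compact connected component of $Y(\mathbb R)$ on which $g$ is positive definite.

**Corollary E.** *The generic type of the unit-speed geodesic equation of $(Y,g)$ is minimal and disintegrated in each of the following cases:*

1. *$N$ has negative sectional curvature or, more generally, an Anosov geodesic flow;*
2. *$N$ has nonpositive curvature and rank one;*
3. *$N$ is a surface of negative Euler characteristic, with no assumption on its curvature.*

*The same conclusion holds for the Lorenz system with parameters $(10,28,8/3)$.*

Case 1 proves the prediction of [J2] in every dimension. The examples of Section 4 show that the hypothesis of Jaoui's criterion alone does not imply disintegration, and that a mixing Anosov flow need not be minimal. We do not classify the finite correspondences that may relate two solutions.

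**Organization of the article.** Section 1 contains the model theory. Section 2 shows that non-disintegrated steps produce zero Lyapunov exponents. Section 3 proves the results above, and Section 4 gives the examples.

## 1. Analysis of the generic type by real factors

We decompose $p$ into steps of three kinds, following the trichotomy of Hrushovski and Sokolović. We then describe each kind in a form suited to dynamics. Our reference for stability theory is [Pi].

### 1.1. A tower of rational factors

Let $L$ be an algebraic closure of $\mathbb R(X)$, with the derivation $\delta$ induced by $v$. Embed $L$ in a saturated differentially closed field $\mathcal U$ with constants $\mathcal C$.

A *closed field* is a small algebraically closed differential subfield of $\mathcal U$ containing $\mathbb C$. We write $\operatorname{acl}(S)$ for the closed field generated by $S$.

The group $\Gamma=\operatorname{Gal}(L/\mathbb R(X))$ commutes with $\delta$. Call a closed field $E\subset L$ *real* if it is $\Gamma$-stable. In that case, minimal polynomials over $\mathbb R(X)$ of elements of $E$ have their coefficients in $E$. So $E$ is the algebraic closure of $E\cap\mathbb R(X)$. This intersection is algebraically closed in $\mathbb R(X)$, and it is the function field of a rational factor of $(X,v)$.

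**Fact 1.1.1.** *Let $E$ be a closed field, and let $a$ be a tuple with $0<\operatorname{trdeg}(\operatorname{acl}(Ea)/E)<\infty$.*

1. *If $\operatorname{tp}(a/E)$ is non-orthogonal to the constants, some tuple $b\in\operatorname{acl}(Ea)$ has a non-algebraic type over $E$ that is internal to the constants.*
2. *Otherwise, some tuple $b\in\operatorname{acl}(Ea)$ has a minimal locally modular type over $E$.*
3. *Let $q$ be a minimal, locally modular, non-disintegrated type over $E$. Then $E\ne\mathbb C$. There is a commutative algebraic $D$-group $G$ over $E$ which is an extension of an abelian variety by a nonzero vector group and has the following property. The kernel $G^\partial$ of its logarithmic derivative $\ell:G\to\operatorname{Lie}G$ is strongly minimal, locally modular, Zariski-dense in $G$ and non-orthogonal to $q$.*

For (1), see [Pi, 7.4.6]. Item (2) follows from [Hr, Theorem 2] and the trichotomy [HS].

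For (3), the type $q$ is non-orthogonal to the Manin kernel of a simple abelian variety $A$ over $E$ that does not descend to the constants ([HS]; see [LM, Fact 4.1] for the field of definition). This kernel is $G^\partial$ for a quotient $G$ of the universal vector extension of $A$ ([Ma], [BP, §§2–3]). We have $G\neq A$ because an abelian variety with a $D$-structure descends to the constants [Bu].

**Definition 1.1.2.** Let $E\subsetneq E'$ be real closed subfields of $L$, in the sense above.

- The step $E\subset E'$ is *internal* if $E'=\operatorname{acl}(Eb)$ with $\operatorname{tp}(b/E)$ internal to the constants.
- Suppose that $E'=\operatorname{acl}(Eb_1\dots b_m)$, where the $b_i$ are independent over $E$ and have minimal locally modular types. The step is *disintegrated* if all these types are disintegrated, and *of Manin type* if none is.

The rank of the step is $\operatorname{trdeg}(E'/E)$ in the first case and $m$ in the other two.

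**Lemma 1.1.3.** *There is a tower $\mathbb C=E_0\subset\dots\subset E_r=L$ made of such steps. Its first step is disintegrated if $p$ is orthogonal to the constants, and internal otherwise.*

*Proof.* Given $E_j\neq L$, choose $b\in L$ by Fact 1.1.1. Its finitely many $\Gamma$-conjugates have types of the same kind over $E_j$. Let $E_{j+1}$ be the closed field they generate over $E_j$. In the minimal case, take a maximal independent set of conjugates as the $b_i$. ∎

**Lemma 1.1.4.** *Let $E\subset E'$ be an internal step, $Z$ the factor attached to $E$, and $f\in E'\cap\mathbb R(X)$. For $k$ large, let $W$ be the $(k+1)$-fold fibre power of $X$ over $Z$, with points $(\bar x,x)=(x_1,\dots,x_k,x)$. There is a finite tuple $\Phi$ of first integrals in $\mathbb R(W)$ such that $f(x)$ is algebraic over $\mathbb R(\bar x)(\Phi)$.*

*Proof.* The generic fibre of $X\dashrightarrow Z$ is absolutely irreducible. So $W$ is irreducible once $X$ is shrunk to be smooth over $Z$. Its generic point consists of independent realizations of a stationary type over $\mathbb R(Z)$.

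By almost internality, $f(x)$ is algebraic over $\mathbb R(\bar x)\mathcal C$ for $k$ large. The lemma follows because $\mathbb R(W)$ and $\mathcal C$ are linearly disjoint over the constants of $\mathbb R(W)$. ∎

### 1.2. Towers of disintegrated steps

Call a tuple *hereditarily disintegrated* if its type over $\mathbb C$ has a finite analysis in minimal disintegrated types. This class is stable under concatenation and algebraic closure. Every minimal type that is non-orthogonal to an extension of such a type is disintegrated [J1, §1.1].

Such a tuple $a$ is also one-based [Wa]: for all sets $E$ and $S$, it is independent from $S$ over $\operatorname{acl}(Ea)\cap\operatorname{acl}(ES)$. The next lemma is a local form of Goode's total triviality [Go].

**Lemma 1.2.1.** *Let $a,b_1,\dots,b_n$ be hereditarily disintegrated and let $E$ be a closed field. If $a$ is independent from each $b_i$ over $E$, it is independent from $(b_1,\dots,b_n)$ over $E$.*

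*Proof.* By induction we may take $n=2$. Suppose the conclusion fails. One-basedness and Fact 1.1.1 give
$$e\in\operatorname{acl}(Ea)\cap\operatorname{acl}(Eb_1b_2)$$
with $\operatorname{tp}(e/E)$ minimal and disintegrated. By hypothesis, $e\notin\operatorname{acl}(Eb_i)$ for $i=1,2$. Replace $E$ by $\operatorname{acl}(Eb_1)\cap\operatorname{acl}(Eb_2)$. These properties of $e$ persist, and now $b_1$ and $b_2$ are independent over $E$.

Take jointly independent copies $b_1^i,b_2^j$ for $1\le i,j\le k$. Choose $e_{ij}$ such that $(b_1^i,b_2^j,e_{ij})$ has the type of $(b_1,b_2,e)$ over $E$.

For $(i,j)\ne(i',j')$, the intersection of $\operatorname{acl}(Eb_1^ib_2^j)$ and $\operatorname{acl}(Eb_1^{i'}b_2^{j'})$ lies in $\operatorname{acl}(Eb_1^i)$ or in $\operatorname{acl}(Eb_2^j)$. The $e_{ij}$ are therefore pairwise independent, and hence independent by disintegration. Comparing Lascar ranks gives
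$$k^2\le k\,\big(\mathrm{RU}(b_1/E)+\mathrm{RU}(b_2/E)\big),$$
which fails for $k$ large. ∎

**Proposition 1.2.2.** *If all steps of the tower are disintegrated, then $(X,v)$ is generically disintegrated.*

*Proof.* Let $Z\subset X^n$ be irreducible, invariant and dominant over each factor. Let $(a_1,\dots,a_n)$ realize its generic type. Each $a_i$ is hereditarily disintegrated.

For a set $S$, let $\Omega(S)\subset\Omega_{\mathcal U/\mathbb C}$ be the span of the differentials of the elements of $\operatorname{acl}(S)$. Its dimension is the transcendence degree of $\operatorname{acl}(S)$ over $\mathbb C$.

Fix $m\le n$. For $j<m$, put $C_j=\operatorname{acl}(a_j)\cap\operatorname{acl}(a_m)$, and let $E$ be the closed field generated by the $C_j$. The tuple $a_m$ is independent from $a_j$ over $C_j$. Since $C_j\subset E\subset\operatorname{acl}(a_m)$, it is also independent from $a_j$ over $E$. By Lemma 1.2.1, it is independent from $(a_1,\dots,a_{m-1})$ over $E$. Therefore
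$$\Omega(a_m)\cap\sum_{j<m}\Omega(a_j)=\Omega(E)=\sum_{j<m}\Omega(C_j)\subset\sum_{j<m}\Omega(a_m)\cap\Omega(a_j).$$

By induction on $m$, the kernel of $\bigoplus_i\Omega(a_i)\to\Omega_{\mathcal U/\mathbb C}$ is spanned by elements with only two nonzero components. This kernel is the conormal space of $Z$ at $(a_1,\dots,a_n)$. Its elements supported on $\{i,j\}$ form the conormal space of $\pi_{ij}^{-1}(\overline{\pi_{ij}(Z)})$.

The scheme-theoretic intersection of these inverse images thus has a tangent space of dimension $\dim Z$ at the generic point of $Z$. Hence $Z$ is one of its components. ∎

### 1.3. Steps of Manin type

The following is a concrete version of Hrushovski's description of locally modular types by affine spaces [Hr].

**Proposition 1.3.1.** *Let $q=\operatorname{tp}(b/E)$ and $G$ be as in Fact 1.1.1(3). There is a point $e\in G$, Zariski-generic over $E$, such that $\operatorname{acl}(Ee)=\operatorname{acl}(Eb)$ and $\ell(e)\in\operatorname{Lie}G(E)$.*

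*Proof.* By non-orthogonality, there are a closed field $D\supset E$, independent from $b$ over $E$, and a point $g\in G^\partial$ that is algebraic over $Db$ but not over $D$. Replacing $D$ by $\operatorname{acl}(E,\operatorname{Cb}(bg/D))$, we may assume that $D/E$ has a finite transcendence basis $d$.

Take a Morley sequence $(b_i,g_i)_{i\le m}$ in $\operatorname{tp}(bg/D)$ with $m-1>|d|$. Put $E_*=\operatorname{acl}(Eb_1\dots b_m)$. This field is independent from $D$ over $E$.

By [HP], $\operatorname{tp}(g_1\dots g_m/E_*)$ is the generic type of a coset of a connected $E$-definable subgroup $H\subset(G^\partial)^m$. The rank of $H$ is at most $|d|$. The pairs $(b_i,g_i)$ can be permuted by automorphisms fixing $D$, so $H$ is invariant under permutations of the coordinates.

Suppose that $h\mapsto h_1-h_2$ is nonzero on $H$. It is then onto $G^\partial$. Subtracting from $h$ its image under the transposition $(12)$ shows that $H$ contains every $(y,-y,0,\dots,0)$. By symmetry, $H$ has rank at least $m-1$, a contradiction. Hence $g_1-g_2\in G(E_*)$.

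We now specialize $D$, ignoring the derivation. For $i=1,2$, the affine coordinates of $g_i$ satisfy polynomial equations over $\operatorname{acl}(Eb_i)[d]$. Let $R$ be the $E_*$-algebra generated by $d$, these coordinates and the inverses of the leading coefficients of these equations.

The map $d:\operatorname{Spec}R\to\mathbb A^{|d|}_{E_*}$ is dominant, so its image contains an $E$-point. An $E_*$-point above it specializes $g_i$ to some $f_i\in G(\operatorname{acl}(Eb_i))$, with
$$f_1-f_2=g_1-g_2\in G^\partial\setminus G(E).$$
Thus $\ell(f_1)=\ell(f_2)$ is rational over $\operatorname{acl}(Eb_1)\cap\operatorname{acl}(Eb_2)=E$, and some $f_i$ is not rational over $E$. An automorphism over $E$ sending $b_i$ to $b$ sends this $f_i$ to a point $e$.

Minimality of $q$ gives $\operatorname{acl}(Ee)=\operatorname{acl}(Eb)$. The $E$-definable set $e+G^\partial$ is strongly minimal and Zariski-dense, so it meets each proper subvariety of $G$ in a finite set. Hence $e$ is Zariski-generic over $E$. ∎

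## 2. Lyapunov exponents along the fibres

In this section $(X,v)$ satisfies $(H_c)$. As in [J3], we compare the tangent spaces of the fibres of a factor with the hyperbolic splitting. The new point is to use Lebesgue-typical orbits, which spend most of their time away from any given subvariety.

"Almost every" refers to Lebesgue measure, and $U$ always denotes a nonempty Zariski-open subset of $X$. Norms come from a Riemannian metric on $M$.

### 2.1. Typical points

**Definition 2.1.1.** An *invariant field of subspaces* on $U$ assigns to each $x\in U(\mathbb R)$ a finite set $\mathcal F(x)$ of real vector subspaces of $T_xM\otimes\mathbb C$. We require that it be given locally by finitely many continuous maps to Grassmannians, and that $D\phi_t\,\mathcal F(x)=\mathcal F(\phi_tx)$ whenever $x,\phi_tx\in U(\mathbb R)$.

**Construction 2.1.2.** Let $X'\to U_{\mathbb C}$ be a finite étale cover, with the lifted vector field. Suppose that $x,\phi_tx\in U(\mathbb R)$.

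The trajectory of $x$ extends holomorphically to a thin rectangle around $[0,t]$, where it leaves $U$ at finitely many times. Choose a path $\sigma$ from $0$ to $t$ in this rectangle that avoids those times. Integrating along $\sigma$ gives, at each $x'$ above $x$, a germ of biholomorphism $\psi$ of $X'$ lifting $\phi_t$. The same path can be used for finitely many trajectories.

For a closed field $E\subset L$, let $F_E$ be the common kernel of the differentials of a transcendence basis of $E$. For suitable $U$ and $X'$, it is the tangent bundle to the fibres of a smooth morphism of $D$-varieties with source $X'$. The germs $\psi$ send fibres to fibres. So the spaces $F_E(x')$, for $x'$ above $x$, form an invariant field of subspaces. If $E$ is real, $F_E$ is single-valued and defined over $\mathbb R$.

**Lemma 2.1.3.** *There is a set $B\subset M$ of positive measure, consisting of points with complete orbits, with the following properties. Each $x\in B$ carries complementary projectors $P^s,P^c,P^u$ of $T_xM$ with $\operatorname{rank}P^c\le c$ and $P^cv=v$. Moreover:*

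- **(T1)** *As $t\to+\infty$, the norms of $D\phi_tP^s$, $D\phi_{-t}P^u$, $P^u(D\phi_t)^{-1}$ and $P^s(D\phi_{-t})^{-1}$ tend to $0$.*
- **(T2)** *For every $U$ and almost every $x\in B$, there is a compact $K\subset U(\mathbb R)$ that each half-orbit of $x$ visits during a set of times of lower density greater than $1/2$.*
- **(T3)** *For every invariant field of subspaces $\mathcal F$ and almost every $x\in B$, the three projectors preserve each member of $\mathcal F(x)$.*

*Proof.* In case (a), let $B$ be a set of full $\mu$-measure made of Oseledets-regular points at which the density of $\mu$ is positive. Group the Oseledets spaces according to the sign of the exponent. Then (T1) holds because the angles between these spaces decay subexponentially. Birkhoff's theorem, applied to a compact exhaustion of $U(\mathbb R)$, gives (T2).

For (T3), lift $\mu$ by normalized counting measure to the set of pairs $(x,F)$ with $F\in\mathcal F(x)$. The lift is invariant under the time-one map. Oseledets' theorem for the tautological bundle shows that almost every $F$ is spanned by vectors with equal forward and backward exponents. Each such vector lies in a complexified Oseledets space.

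In case (b), use the Anosov splitting, for which (T1) is clear. Almost every point equidistributes towards an ergodic measure $\mu^+$ in the future and an ergodic measure $\mu^-$ in the past, both of full support [BR]. Let $B$ be the set of these points.

The orbits contained in $X\setminus U$ form a proper closed invariant set, which is therefore $\mu^\pm$-null. Every other orbit meets $X\setminus U$ at a discrete set of times. By invariance and Fubini's theorem, $\mu^\pm(U(\mathbb R))=1$. Any compact $K\subset U(\mathbb R)$ whose interior has $\mu^\pm$-measure greater than $1/2$ then gives (T2).

At a periodic point $x\in U(\mathbb R)$, a power of the derivative of the return map fixes each member of $\mathcal F(x)$. The projectors are real polynomials in this power. Since periodic points are dense, (T3) follows by continuity. ∎

**Lemma 2.1.4.** *Let $x\in B$, let $F\subset T_xM\otimes\mathbb C$ be a real subspace preserved by the projectors, and let $u\in T_xM\otimes\mathbb C$. If $\operatorname{dist}(D\phi_tu,D\phi_tF)$ is bounded along a sequence $t\to+\infty$, then $P^uu\in F$. If it is bounded along a sequence $t\to-\infty$, then $P^su\in F$.*

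*Proof.* Write $D\phi_tu=D\phi_tf_t+r_t$, with $f_t\in F$ and $r_t$ bounded. Then
$$P^uu=P^uf_t+P^u(D\phi_t)^{-1}r_t.$$
The first term lies in $F$, and the second tends to $0$ by (T1). The other case is symmetric. ∎

### 2.2. Internal steps

Along an internal step, the flow moves the fibres by algebraic maps whose degree is bounded independently of time. Such maps cannot stretch a set of positive measure indefinitely.

**Proposition 2.2.1.** *If $E\subset E'$ is an internal step, then $P^sF_E+P^uF_E\subset F_{E'}$ at almost every point of $B$.*

*Proof.* Let $\pi:X\dashrightarrow Z$ be the factor attached to $E$. Choose a transcendence basis $f_1,\dots,f_q\in\mathbb R(X)$ of $E'/E$. Choose $U$ affine such that $\pi$ is a morphism of smooth $D$-varieties on $U$, the map $(\pi,f_1,\dots,f_q)$ is smooth, and Construction 2.1.2 applies. Then $F_{E'}=F_E\cap\bigcap_i\ker df_i$.

Fix $f=f_i$, and take $W$ and $\Phi$ as in Lemma 1.1.4, with $U$ in place of $X$. There is a dense open set $W^\circ\subset W$ on which $\Phi$ is regular and on which $f(x)$ takes finitely many values once $\bar x$ and $\Phi(\bar x,x)$ are fixed.

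Let $Q\Subset U(\mathbb R)$ be a box with Nash coordinates $(z,\xi)$ in which $\pi=z$. Consider the segments $s\mapsto\gamma(s)$ of $Q$ parallel to a given $\xi$-axis. For $\bar x,\bar y\in U(\mathbb R)^k$, put
$$S(\gamma,\bar x,\bar y)=\big\{(s,f(y)) : (\bar x,\gamma(s)),(\bar y,y)\in W^\circ(\mathbb R),\ \Phi(\bar x,\gamma(s))=\Phi(\bar y,y)\big\}.$$
These sets form a semialgebraic family of subsets of $\mathbb R^2$. Their vertical fibres are finite, so they have dimension at most one. By uniform finiteness, there is an integer $d$ such that, in each of them, all but finitely many horizontal fibres have at most $d$ points.

Fix $t$, and let $Q_t\subset Q$ be the open set where $\phi_t$ is defined and takes values in $U$. By analytic continuation in time, the diagonal map $\phi_t$ sends $W(\mathbb R)\cap Q_t^{k+1}$ diffeomorphically onto an open subset of $W(\mathbb R)$. It preserves $\Phi$ whenever both endpoints lie in $W^\circ$, which is the case almost everywhere.

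By Fubini's theorem, for almost every $\gamma$ meeting $Q_t$ there is $\bar x$ such that the graph of
$$h(s)=f(\phi_t\gamma(s))$$
lies in $S(\gamma,\bar x,\phi_t\bar x)$, outside a null set of values of $s$. The area formula gives
$$\int_{|h|\le R}|h'(s)|\,ds\le2Rd,$$
and this bound does not depend on $t$.

Put $N_t(x)=\sum_i\|d_x(f_i\circ\phi_t)|_{F_E}\|$. Integrating over the segments and summing over the axes and the $f_i$, we obtain, for each compact $K\subset U(\mathbb R)$,
$$\sup_t\int_{Q_t}\mathbf 1_K(\phi_tx)\,N_t(x)\,dx<\infty .$$
By Fatou's lemma, for almost every $x\in B\cap Q$,
$$\liminf_{\tau\to\infty}\frac1\tau\int_0^\tau\mathbf 1_K(\phi_tx)\,N_t(x)\,dt<\infty .$$

Let $K$ run through a countable exhaustion and apply (T2). For almost every $x\in B\cap Q$, there is a sequence $t\to+\infty$ along which $\phi_tx$ stays in a compact subset of $U(\mathbb R)$ and $N_t(x)$ is bounded. For $u\in F_E(x)$, the distance from $D\phi_tu$ to $F_{E'}(\phi_tx)$ is then bounded along this sequence.

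By (T3) and Lemma 2.1.4, $P^uu\in F_{E'}$. Reversing time treats $P^su$, and countably many boxes cover $U(\mathbb R)$. ∎

### 2.3. Steps of Manin type

Here the flow no longer acts on the fibres by algebraic maps. We use instead the transcendence of the maximal compact subgroup of $G$.

**Lemma 2.3.1.** *Let $G$ be a connected commutative complex algebraic group that is not semi-abelian, and let $T$ be the maximal compact subgroup of $G(\mathbb C)$. No semialgebraic subset of a coset of $T$ is Zariski-dense in $G$.*

*Proof.* Suppose that $S$ is such a subset. We may assume that $S$ is a connected Nash manifold with $0\in S\subset T$. Let $G'$ be the Weil restriction of $G$ to $\mathbb R$, so that $G'(\mathbb R)=G(\mathbb C)$.

The Zariski closure of $S$ in $G'$ is absolutely irreducible of dimension $\dim S$. It generates a connected real algebraic subgroup $H$. For $m$ large, the alternating sum $S^{2m}\to H(\mathbb R)$ is a submersion at some point.

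Hence $T$ contains the identity component of $H(\mathbb R)$, which is therefore compact. The unipotent part of $H$ is a vector group defined over $\mathbb R$, so it is trivial. Thus $H_{\mathbb C}$ is semi-abelian.

The image of $H_{\mathbb C}$ under the projection $G'_{\mathbb C}\to G$ is closed and contains $S$. So $G$ is a quotient of a semi-abelian variety, a contradiction. ∎

**Proposition 2.3.2.** *Let $E\subset L$ be a closed field that is real. Let $b\in L$ have a minimal, locally modular, non-disintegrated type over $E$. For almost every $x\in B$ and every $x'$ above $x$,*
$$P^cF_E(x)\not\subset F_{\operatorname{acl}(Eb)}(x').$$

*Proof.* Let $\pi:X\dashrightarrow Z$ be the factor attached to $E$, and take $G$ and $e$ from Proposition 1.3.1. Spreading them out and shrinking $U$, we obtain:

- a finite étale cover $X'\to U_{\mathbb C}$ and an étale map $Z'\to Z_{\mathbb C}$;
- a smooth morphism of $D$-varieties $X'\to Z'$ lifting $\pi$;
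- a $D$-group scheme $\mathcal G\to Z'$ which is a vector extension of an abelian scheme;
- a smooth $Z'$-morphism $e:X'\to\mathcal G$.

We may assume that $\ell(e)$ is defined over $\mathbb C(Z')$. Then $(y_1,y_2)\mapsto e(y_1)-e(y_2)$ is a morphism of $D$-varieties $X'\times_{Z'}X'\to\mathcal G$.

Write $de:F_E\to\operatorname{Lie}\mathcal G$ for the fibrewise differential, translated to the origin. It is surjective, with kernel $F_{\operatorname{acl}(Eb)}$.

*Transport of the group.* Use Construction 2.1.2, and let $z$ and $z_t$ be the endpoints of the induced trajectory in $Z'$. Above this trajectory, the zero section is a trajectory of $\mathcal G$, and sums of trajectories are trajectories. A neighbourhood of $0$ in $\mathcal G_z$ can be transported along $\sigma$, and it generates $\mathcal G_z$. Transport therefore defines an isomorphism of complex Lie groups $\Theta:\mathcal G_z\to\mathcal G_{z_t}$. It satisfies
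$$e(\psi y_1)-e(\psi y_2)=\Theta\big(e(y_1)-e(y_2)\big),\qquad de\circ D\psi=d\Theta\circ de. \tag{1}$$

Let $T_z$ be the maximal compact subgroup of $\mathcal G_z$. Its Lie algebra is the real span of the period lattice $\ker\exp$, so it varies continuously with $z$. Also $\Theta(T_z)=T_{z_t}$. Thus the real subspaces
$$\widehat F=de^{-1}(\operatorname{Lie}T)$$
form an invariant field of subspaces. Let $B_0\subset B\cap U(\mathbb R)$ be a subset of full measure where (T2) holds for $U$ and (T3) holds for $\widehat F$.

*Choice of a second point.* By Fubini's theorem, almost every $x\in B_0$ has the following property: $B_0$ has positive measure in every neighbourhood of $x$ in its real $\pi$-fibre.

Take a small connected semialgebraic neighbourhood of such an $x$ in its fibre, and lift it to a set $S\ni x'$. The set $S$ lies over a single point $z\in Z'$. A holomorphic function on $X'_z$ that vanishes on $S$ vanishes near $x'$. Since $e$ is a submersion, $e(S)$ is Zariski-dense in $\mathcal G_z$.

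By Lemma 2.3.1, the real-analytic map $S\to\mathcal G_z/T_z$ is non-constant, so its level sets are null. We can therefore choose $y'\in S$, above some $y\in B_0$, such that
$$g=e(y')-e(x')\notin T_z .$$
Choose a complex vector $u\in F_E(x)$ with $\exp(de(u))=g$. Then $u\notin\widehat F(x')$.

*Simultaneous returns.* Two sets of lower density greater than $1/2$ have unbounded intersection. So there is a sequence $t\to+\infty$ along which $\phi_tx$ and $\phi_ty$ both stay in a compact subset of $U(\mathbb R)$.

Since $X'\to U_{\mathbb C}$ is finite, (1) shows that $\Theta(g)$ stays in a compact subset of $\mathcal G(\mathbb C)$. The relative exponential is open and surjective, so $\Theta(g)=\exp\eta_t$ with $\eta_t$ bounded. By (1) we also have $\Theta(g)=\exp(de(D\phi_tu))$. Hence
$$de(D\phi_tu)\in\eta_t+\operatorname{Lie}T_{z_t}.$$

As $de$ has a bounded right inverse over compact sets, $D\phi_tu$ stays at bounded distance from $\widehat F(\psi x')=D\phi_t\widehat F(x')$. Lemma 2.1.4 gives $P^uu\in\widehat F(x')$. The same argument for negative times gives $P^su\in\widehat F(x')$.

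Therefore $P^cu\notin\widehat F(x')$. This proves the proposition, since $\widehat F\supset F_{\operatorname{acl}(Eb)}$. ∎

## 3. Dynamical criteria for disintegration and minimality

We first count central directions along the tower. We then treat contact flows, flows of dimension three, and the applications.

### 3.1. Disintegration

*Proof of Theorem A.* Take the tower of Lemma 1.1.3. Choose $x\in B$ at which (T3) and Propositions 2.2.1 and 2.3.2 hold for the finitely many fields involved. Put $c_j=\dim_{\mathbb C}P^cF_{E_j}(x)$, so that
$$c\ge c_0\ge c_1\ge\dots\ge c_r=0 .$$
The difference $c_{j-1}-c_j$ is the rank of $P^c$ on $F_{E_{j-1}}/F_{E_j}$.

For an internal step, Proposition 2.2.1 shows that $P^c$ is the identity on this quotient. So $c_{j-1}-c_j$ equals the rank of the step.

For a step of Manin type, the independence of $b_1,\dots,b_m$ gives a $P^c$-equivariant isomorphism
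$$F_{E_{j-1}}/F_{E_j}\simeq\bigoplus_{i=1}^mF_{E_{j-1}}/F_{\operatorname{acl}(E_{j-1}b_i)}.$$
By Proposition 2.3.2, $P^c$ is nonzero on each summand, so $c_{j-1}-c_j\ge m$. Summing over the steps gives the bound $c$.

If $p$ is orthogonal to the constants, the first step is disintegrated and $\delta$ is nonzero on $E_1$. We may then choose $x$ so that $v(x)\notin F_{E_1}(x)$. Since $P^cv=v$, this gives $c_1\le c-1$, and the second bound follows. ∎

*Proof of Theorem B.* If $p$ is orthogonal to the constants, Theorem A shows that every step is disintegrated, and Proposition 1.2.2 applies. Otherwise the first step is internal, and its rank is one by Theorem A.

A component of $M$ is Zariski-dense in $X$. So a mixing Anosov flow on a compact component satisfies both $(H_1)$ and the hypothesis of Jaoui's criterion. ∎

### 3.2. Minimality of contact flows

We show that a proper factor would force a linear differential equation to appear in the fibres. This is a differential-algebraic counterpart of the classical local description of Legendrian fibrations by cotangent bundles.

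*Proof of Theorem C.* We have $\alpha(u)=\alpha(D\phi_tu)$ wherever both sides are defined. By (T1) and (T2), at almost every point of $B$ the form $\alpha$ vanishes on the images of $P^s$ and $P^u$. Thus
$$\ker\alpha=\ker P^c,\qquad\operatorname{im}P^c=\mathbb Rv. \tag{2}$$

Suppose that the first step is internal, and take a non-constant $f\in E_1\cap\mathbb R(X)$. By Proposition 2.2.1 and (2), $\alpha\wedge df$ vanishes on a set of positive measure, hence everywhere. Then $\alpha\wedge d\alpha=0$, a contradiction. So $p$ is orthogonal to the constants, and by Theorem A every tuple of $L$ is hereditarily disintegrated.

Choose $b\in E_1$ with a minimal disintegrated type over $\mathbb C$, and put $E=\operatorname{acl}(b)$. The derivation is nonzero on $E$, so generically $v\notin F_E$. By (T3) and (2), $F_E\subset\ker\alpha$ above almost every point of $B$. These points are Zariski-dense, so the inclusion holds generically.

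If $y_1,\dots,y_k$ is a transcendence basis of $E$, we can therefore write
$$\alpha=\sum_{i=1}^k a_i\,dy_i,\qquad a_i\in L .$$
Since $E$ is a differential field, $d(\delta y_i)=\sum_j\lambda_{ij}\,dy_j$ with $\lambda_{ij}\in E$. The identity $\mathcal L_v\alpha=0$ becomes
$$\delta a_j=-\sum_i\lambda_{ij}a_i .$$

This is a linear system over $E$, so $\operatorname{tp}(a_1\dots a_k/E)$ is internal to the constants. The tuple is also hereditarily disintegrated. Its type over $E$ is therefore algebraic, that is, $a_i\in E$ for all $i$.

Thus $\alpha$ comes from $\Omega_{E/\mathbb C}$, and $\alpha\wedge(d\alpha)^m\ne0$ forces $k=2m+1$. Hence $L=\operatorname{acl}(b)$, so $p$ is minimal and disintegrated. ∎

### 3.3. Minimality in dimension three

Assume the hypotheses of Theorem D. Construction 2.1.2 remains available, since it does not use $(H_c)$.

The Birkhoff–Smale theorem provides a suspended horseshoe $\Lambda\subset M$. We use the following standard properties [FH]. Periodic points are dense in $\Lambda$. Each point of $\Lambda$ is accumulated by points of $\Lambda$ along both its strong stable and its strong unstable curve. Each local strong unstable curve contains points of $\Lambda$ with dense forward orbit, and symmetrically for stable curves.

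**Lemma 3.3.1.** *The set $\Lambda$ is not contained in a countable union of embedded $C^1$ submanifolds of dimension at most two.*

*Proof.* By Baire's theorem, one of them would contain a nonempty open subset of $\Lambda$. Its tangent space at a point of this subset would contain the flow, stable and unstable directions. ∎

In particular, the periodic points of $\Lambda$ are Zariski-dense. So is any dense orbit of $\Lambda$. Hence $v$ has no non-constant rational first integral, and the constants of $L$ are $\mathbb C$.

**Lemma 3.3.2.** *No closed field $E\subset L$ has transcendence degree two.*

*Proof.* Such a field gives a finite étale cover $X'\to U_{\mathbb C}$ and a smooth morphism $\rho:X'\to Y$ to a surface with a nowhere vanishing vector field. Let $R\subset X_{\mathbb C}^2$ be the closure of the image of $X'\times_YX'$. It is invariant and of dimension four. Choose a periodic point $x\in\Lambda\cap U$ whose fibre $R_x$ has dimension one.

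Fix a lift $x'$ of $x$. For a suitable multiple $\tau$ of the period, $\phi_\tau$ lifts to a germ fixing $x'$. It therefore preserves the germ $\Sigma$ at $x$ obtained by projecting the $\rho$-fibre through $x'$.

The tangent line of $\Sigma$ is an eigenline of $D_x\phi_\tau$ other than $\mathbb Cv$. Reversing time if necessary, we may assume that it is the unstable line. Then $\phi_{-\tau}$ contracts $\Sigma$ exponentially to $x$, so $\Sigma$ is the complexified local strong unstable curve.

Choose $y\in\Sigma\cap\Lambda$ with dense forward orbit. We have $(x,y)\in R$, and the invariance of $R$ gives $\phi_{n\tau}y\in R_x$ for all $n\geq0$. Taking closures,
$$\Lambda\subset\bigcup_{0\le s\le\tau}\phi_s(\Lambda\cap R_x).$$

The set $R_x\cap M$ is a countable union of points and analytic arcs, each arc being either transverse to $v$ or contained in an orbit. Its saturation by the flow is covered by countably many submanifolds of dimension at most two. This contradicts Lemma 3.3.1. ∎

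*Proof of Theorem D.* By Lemma 3.3.2, $L$ has at most one closed subfield of transcendence degree one. If it has one, this subfield is $\Gamma$-stable and gives a one-dimensional rational factor.

Otherwise, no closed field lies strictly between $\mathbb C$ and $L$. By Lemma 1.1.3, either $p$ is minimal and disintegrated, or $\mathbb C\subset L$ is an internal step.

In the latter case, Lemma 1.1.4 gives first integrals $\Phi$ on $X^{k+1}$ such that $x\mapsto\Phi(\bar x,x)$ is generically an immersion. Choose a point $(\bar x,x)$ where it is an immersion, with all coordinates periodic points of $\Lambda$. This point is recurrent, since it moves by a linear flow on a torus. For a nonzero stable vector $u$ at $x$,
$$d\Phi(0,u)=d\Phi(0,D\phi_tu)\longrightarrow0$$
along the return times. This is a contradiction, and the dichotomy follows.

Now let $\pi:(X,v)\dashrightarrow(Y,w)$ be a factor, with $Y$ a smooth projective real curve. We have $w\neq0$. Let $\theta$ be the rational $1$-form with $\theta(w)=1$.

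Suppose that $v$ preserves a contact form $\alpha$. Both $\alpha$ and $\pi^*\theta$ annihilate the stable and unstable lines at the periodic points of $\Lambda$ where they are defined. Hence $\alpha\wedge\pi^*\theta=0$, and so $\alpha\wedge d\alpha=0$, a contradiction.

Suppose finally that $K$ is a Zariski-dense, weakly mixing compact invariant set. For $x\in K$ in the domain of $\pi$, the map $t\mapsto\pi(\phi_tx)$ extends to an analytic curve $\gamma_x:\mathbb R\to Y(\mathbb R)$ with $\gamma_x^*\theta=dt$. This identity forces $w$ to be regular along $\gamma_x$. So two such curves that agree at one time agree at all times.

Choose $x_1,x_2,x_3\in K$ with distinct images on one circle of $Y(\mathbb R)$. The flow preserves the cyclic order of the images. No orbit in $K^3$ can then pass from a small neighbourhood of $(x_1,x_2,x_3)$ to a small neighbourhood of $(x_2,x_1,x_3)$. This contradicts weak mixing. ∎

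### 3.4. Applications

*Proof of Corollary E.* The unit tangent variety of $(Y,g)$ is smooth and absolutely irreducible, being a bundle of irreducible affine quadrics. The geodesic field preserves the Liouville form, which is an algebraic contact form.

In case 1, the Liouville measure satisfies $(H_1)$. In case 2, the vectors of rank one form a nonempty invariant open set. On this set, almost everywhere, only the flow direction has exponent zero ([Pe], [BB]; see also [BCFT]). The normalized restriction of the Liouville measure therefore satisfies $(H_1)$. Theorem C applies in both cases.

In case 3, the geodesic flow has positive topological entropy [Di]. A smooth flow without fixed points on a closed three-manifold, with positive entropy, has a transverse homoclinic orbit ([Ka]; for flows see [LY], [LS]). Theorem D applies.

The classical Lorenz attractor [Tu] is a nontrivial homoclinic class and is the support of its physical measure [AP]. This measure is mixing [LMP], so the attractor is topologically mixing. It contains a horseshoe, so it is Zariski-dense by Lemma 3.3.1. Theorem D applies again. ∎

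**Remark 3.4.1.** Let $N$ be negatively curved and let $V$ be any regular potential. After rescaling, the flow of the Hamiltonian $\frac12g+V$ on a high energy level is a small perturbation of the geodesic flow. By structural stability, it is a transitive Anosov flow without a global cross-section, and hence it is mixing [Pl]. By Theorem B, every sufficiently high energy level is generically disintegrated. In [J1], orthogonality to the constants is obtained for very general potentials.

## 4. Limits of the criteria

The first two examples satisfy the hypothesis of Jaoui's criterion without being disintegrated. The third separates Theorem B from Theorem C. The negatively curved algebraic manifolds used below exist by [J2, Theorem A].

### 4.1. One more zero exponent

Let $X$ be the variety of orthonormal pairs $(u_1,u_2)$ tangent to a compact, orientable, negatively curved three-manifold. Move $u_1$ by the geodesic flow and $u_2$ by parallel transport. This flow satisfies $(H_2)$ and is mixing [BG].

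Consider the triples of frames with the same $u_1$ and with
$$u_2''=2g(u_2,u_2')\,u_2'-u_2 .$$
They form an invariant hypersurface in the third fibre power of $X$ over the unit tangent variety. Each of its three projections is dense in the second fibre power. So $(X,v)$ is not generically disintegrated, and the bound $c-1$ of Theorem A is attained.

The bound $c$ is attained by linear flows on $(S^1)^c$.

### 4.2. A Zariski-dense hyperbolic attractor

Let $(X,v)$ be the geodesic equation of a compact negatively curved surface, and let $f$ be a non-constant regular function. Let $\lambda>0$ be transcendental over a finitely generated field of definition $k$. On $X\times\mathbb A^1$, add the equation $y'=-\lambda y+f$.

The graph $K$ of the function
$$x\mapsto\int_0^\infty e^{-\lambda s}f(\phi_{-s}x)\,ds$$
is a mixing hyperbolic attractor. The relation $y_1+y_3=2y_2$ over a common point of $X$ shows that the equation is not generically disintegrated.

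We check that $K$ is Zariski-dense. Otherwise, averaging the sheets of its closure gives a rational solution $h$ of $\delta h+\lambda h=f$. Since $(X,v)$ is orthogonal to the constants, $h$ is unique, so $h\in k(X)(\lambda)$.

View $h$ as a rational function of $\lambda$. At a finite pole $\lambda_0$ with leading coefficient $r$, the equation gives $\delta\lambda_0=0$ and $\delta r=-\lambda_0r$. Orthogonality forces $r\in\mathbb C$, and so $\lambda_0=0$. Thus $h$ is a Laurent polynomial in $\lambda$.

Its expansion at infinity is $\sum_{j\geq0}(-\delta)^jf\,\lambda^{-j-1}$, so $\delta^jf=0$ for some $j$. Orthogonality then makes $f$ constant, a contradiction.

Hence $(H_1)$ cannot be replaced by the existence of a Zariski-dense hyperbolic set, already in dimension four.

### 4.3. A non-minimal mixing Anosov flow

Tomter [To] constructed a transitive Anosov flow on a torus bundle over a three-dimensional geodesic flow, with an invariant zero section. By Nash approximation [AM], we can identify the total space and the base with real components of smooth irreducible affine varieties $X$ and $Y$. We can do so with a morphism $\pi:X\to Y$ that is $C^2$-close to the bundle projection.

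Approximate the two generators in the $C^1$ topology by rational fields $\tilde v$ and $w$, regular on these components. Put
$$v=\tilde v+(d\pi)^\dagger\big(w\circ\pi-d\pi(\tilde v)\big),$$
where $(d\pi)^\dagger$ is the right inverse of $d\pi$ given by the Euclidean metric. Then $v$ is rational, it is $C^1$-close to Tomter's field, and $d\pi(v)=w$.

By structural stability, the flow of $v$ is transitive Anosov. It has no global cross-section, because the geodesic flow on the zero section has none. It is therefore mixing [Pl]. So $(X,v)$ is generically disintegrated by Theorem B, while the factor $(Y,w)$ shows that its generic type is not minimal.
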